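\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newcommand{\Acal}{{\mathcal{A}}}
\newcommand{\Ncal}{{\mathcal{N}}}
\newcommand{\RR}{\mathbb{R}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{question}[proposition]{Question}
\newtheorem{example}[proposition]{Example}
\newtheorem{assumption}[proposition]{Assumption}

\numberwithin{equation}{section}

\begin{document}

\title[Closed sub-Riemannian and sub-Finsler geodesics]{Closed sub-Riemannian and sub-Finsler geodesics in contact $3$-manifolds}
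\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every sub-Finsler metric on a closed contact $3$-manifold has infinitely many closed geodesics, and that the number of prime ones of length at most $L$ grows faster than $L^2$. We assume neither genericity nor reversibility, and nothing about the topology. In particular, Katok's Finsler spheres have no contact analogue in dimension $3$.

The geodesics we find have large magnetic momentum and creep along the Reeb flow. To close them up we show that every $3$-dimensional Reeb flow, however degenerate, has a set of simple periodic orbits that persists for homological reasons.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction} \label{sec:introduction}

A plane field $\xi$ on a $3$-manifold $M$ is a \textbf{contact structure} if it is locally the kernel of a $1$-form $\alpha$ with $\alpha\wedge d\alpha\neq0$. A \textbf{contact sub-Finsler manifold} $(M,\xi,f)$ carries in addition a Finsler norm $f:\xi\to\RR$. By this we mean a positively homogeneous function that, away from the zero section, is smooth and positive and whose square has positive definite fibre Hessian. We do not ask that $f(-v)=f(v)$. When $f^2$ is quadratic, the manifold is \textbf{sub-Riemannian}.

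The norm measures the length of curves tangent to $\xi$, and the unit speed curves that locally minimise it are the \textbf{geodesics}. A periodic geodesic is said to be \textbf{closed}, and it is \textbf{prime} if it is not an iterate of a shorter one. We write $\Ncal(L)\in\{0,1,\dots,\infty\}$ for the number of prime closed geodesics of length at most $L$, up to shifts in time.

The \emph{closed geodesics problem} asks whether every metric on a closed manifold has infinitely many of them. The answer depends on the class of metrics. It is positive for Riemannian surfaces, where the last case was the sphere, due to Bangert \cite{Ban} and Franks \cite{Fr}. It is negative for Finsler metrics: Katok found examples on spheres, $\SS^3$ among them, with finitely many \cite{Ka,Zi}.

Less is known in the sub-Riemannian setting. Minimising length in free homotopy classes gives many closed geodesics when the fundamental group is large, but none on $\SS^3$. Lerario and Mondino \cite{LM} proved that every closed contact sub-Riemannian manifold has at least one. In dimension $3$, Colin de Verdi\`ere, Hillairet and Tr\'elat \cite{CHT} showed that geodesics of large momentum spiral around the Reeb flow. Colin de Verdi\`ere \cite{CdV} found infinitely many closed ones around a non-degenerate periodic Reeb orbit, which solves the problem for generic sub-Riemannian metrics. As far as we know, the case of an arbitrary metric has remained open. We settle it, in the sub-Finsler class as well:

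\begin{theorem*}
Let $(M,\xi,f)$ be a closed contact sub-Finsler $3$-manifold. Then
\[ \lim_{L\to\infty}\frac{\Ncal(L)}{L^2}=\infty. \]
In particular, there are infinitely many closed geodesics with pairwise distinct images.
\end{theorem*}

We take the cotangent setting and the notion of creeping from the treatment of sub-Finsler billiards by Dahinden and del Pino \cite{DP}. They regard trajectories as broken characteristics in a non-compact cylinder in $T^*M$, whose unbounded coordinate acts as a magnetic field of variable strength. In the Heisenberg group they obtain periodic orbits by adjusting this strength, and \emph{creeping orbits} by letting it diverge. Our construction resembles both. We send the strength to infinity, tuning it so that a trajectory gyrates a whole number of times while it creeps around a periodic Reeb orbit. The trajectory then fails to close by a small jump in position and in magnetic momentum, and a variational principle removes the jump.

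The main difficulty is that a degenerate Reeb orbit may disappear under an arbitrarily small perturbation, and all the orbits may be degenerate. The mere existence of a periodic orbit, which is Taubes' theorem \cite{Ta}, is therefore not enough.

\begin{remark}
Katok's examples are obtained by adding to the Hamiltonian the momentum of a Killing field. A non-zero vector field preserving a contact structure cannot be everywhere tangent to it, so this operation leaves the sub-Finsler class. \hfill$\triangle$
\end{remark}

\subsection{Results and structure}

Section \ref{sec:overview} recalls the cotangent description of geodesics, singles out a contact form, and states the results that we quote. In Section \ref{sec:creeping} we put the end of the unit cylinder in normal form (Proposition \ref{prop:normalForm}), which makes creeping quantitative for any norm.

Section \ref{sec:Reeb} deals with Reeb flows alone. Its outcome, Proposition \ref{prop:essential}, is the main new ingredient. If no periodic orbit is non-degenerate and the flow is not periodic, then some isolated set of simple orbits has non-zero homology. Otherwise we could cancel all orbits of bounded period, which a quantitative form of Taubes' theorem forbids.

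In Section \ref{sec:closing} we close up the creeping trajectories (Proposition \ref{prop:existence}) and count them, proving the Theorem.

\section{An overview of the setting} \label{sec:overview}

\subsection{Cotangent viewpoint}

We follow \cite[Section 3]{DP}. The \textbf{maximised Hamiltonian} $H:T^*M\to\RR$ sends a covector to its maximum over $\{v\in\xi\mid f(v)\leq1\}$. Its level set $S:=H^{-1}(1)$ is the \textbf{unit cylinder}, which is invariant under translations along $\Ann(\xi)$. We write $\lambda$ for the restriction to $S$ of the Liouville form.

A contact structure has no non-constant singular curves. The geodesics are thus the projections of the Hamiltonian orbits in $S$, that is, of the \textbf{characteristics} $\ker d\lambda$, oriented by $\lambda>0$. The length of a geodesic is the integral of $\lambda$ over its lift.

\begin{assumption}
$M$ is closed and connected, and $\xi$ is cooriented. There is no loss in this. Each prime closed geodesic is covered by at most two prime ones in a double cover, and these are not shorter. \hfill$\triangle$
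\end{assumption}

\subsubsection{The preferred contact form}

Given a positive contact form $\alpha$, the map $Z\mapsto-\iota_Zd\alpha$ identifies $\xi$ with $\xi^*$. The dual unit disc of $f$ then becomes a convex body in $\xi$, and replacing $\alpha$ by $g\alpha$ divides its $d\alpha$-area by $g$. This leads to:

\begin{definition}
The \textbf{preferred contact form} $\alpha$ is the one for which this area is $1$ at every point. We write $R$ for its Reeb field and $\varphi^t$ for the Reeb flow.
\end{definition}

Let $\pi:P\to M$ be the circle bundle of covectors in $S$ that annihilate $R$, and let $p$ be its tautological $1$-form. Omitting pullbacks, we have
\begin{equation} \label{eq:cylinder}
S\cong\RR\times P,\qquad \lambda=\tau\alpha+p.
\end{equation}
The coordinate $\tau$ is the \textbf{magnetic momentum}.

\begin{example}
Consider the Heisenberg group, with $\xi=\ker(dz-\frac12(x\,dy-y\,dx))$ and the metric lifted from the plane. The preferred form is $\pi$ times the given one. A geodesic over a circle of radius $\rho$ rises by $\pi\rho^2$ in each turn. To advance a Reeb time $T$ in exactly $k$ turns it needs $k\pi^2\rho^2=T$, and its length is then $2\sqrt{kT}$. This square root is the source of the exponent in the Theorem. \hfill$\triangle$
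\end{example}

It is enough to count characteristics:

\begin{lemma} \label{lem:lifts}
Prime closed geodesics correspond bijectively to simple closed characteristics of $S$. At most two of them have the same image.
\end{lemma}
\begin{proof}
Let $(\tau(t),y(t))$ lift a geodesic arc. Then $y(t)$ is the Legendre dual of the velocity. For each $X\in TP$ with $\alpha(X)=0$ we have $\tau\,d\alpha(\dot y,X)+dp(\dot y,X)=0$, which determines $\tau$. Hence the lift of an arc is unique. If three closed geodesics have the same image, they share an arc, by Baire's theorem. Two of them traverse it in the same direction, so they coincide.
\end{proof}

\subsection{Quoted results}

The only deep input is the following:

\begin{proposition} \label{prop:Taubes}
There is $\Lambda>0$ such that, for every smooth $g:M\to[1/2,2]$, the form $g\alpha$ has a periodic Reeb orbit of period at most $\Lambda$.
\end{proposition}
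\begin{proof}
Each non-zero class $\mathfrak s$ in the embedded contact homology of $(M,\xi)$ has a spectral number $c_{\mathfrak s}$, defined for all positive contact forms of $\xi$, degenerate or not \cite{Hu}. It is homogeneous of degree one, it does not decrease when the form is multiplied by a function $\geq1$, and it is a finite sum of periods \cite{CH,Ir}. By the volume formula \cite{CHR}, some class has $c_{\mathfrak s}(\alpha)>0$. We take $\Lambda=2c_{\mathfrak s}(\alpha)$.
\end{proof}

We also use three classical facts:
\begin{itemize}
\item The periods of a Reeb flow form a set of measure zero; see \cite{Ir}.
\item \emph{Gray stability} \cite{Ge}: given a path of contact forms $\alpha_s$ on $M$ with Reeb fields $R_s$, there is a diffeomorphism pulling $\alpha_1$ back to $g\alpha_0$, with $|\log g|\leq\sup|(\partial_s\alpha_s)(R_s)|$.
\item \emph{Kamke's theorem} \cite{HR}: a nowhere vanishing smooth vector field on an open $2$-disc has, on any relatively compact subdisc, a first integral without critical points.
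\end{itemize}

\section{Creeping at the end of the cylinder} \label{sec:creeping}

We now study the region where $\tau$ is large, using the coordinate $\mu=1/\tau$. In this Section, $O(\mu^j)$ means $\mu^j$ times an object that is smooth up to $\mu=0$.

\subsection{The normal form}

The next statement is a guiding centre expansion in the manner of Littlejohn \cite{Li}. In the sub-Riemannian case it is a variant of the normal form used in \cite{CHT,CdV}.

\begin{proposition} \label{prop:normalForm}
The bundle $P$ has a principal $\RR/\ZZ$-action, with generator $\partial_\theta$, and a connection form $\vartheta$ with the following property. For every $J\geq1$ there are coordinates $(0,\mu_0)\times P$ on the positive end of $S$ in which, up to an exact form,
\begin{equation} \label{eq:normalForm}
\lambda=\mu^{-1}\alpha_\mu+\mu\vartheta+\mu^J\gamma_\mu .
\end{equation}
Here $\alpha_\mu$ and $\gamma_\mu$ are families of $1$-forms on $M$ and $P$, respectively, smooth up to $\mu=0$, and $\alpha_0=\alpha$.
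\end{proposition}
\begin{proof}
Choose a vector field $Z$ on $P$ with $\alpha(Z)=0$ and $\iota_Zd\alpha=-p$. Then $p(Z)=0$, $\mathcal L_Z\alpha=-p$ and $\mathcal L_Zp=\iota_Zdp$. We apply to each level $\{\mu\}\times P$ the time $\mu$ flow of $Z$. No term in $d\mu$ appears, and Taylor's formula turns Equation \eqref{eq:cylinder} into
\[ \lambda=\mu^{-1}\alpha+\mu\beta+O(\mu^2),\qquad \beta:=\tfrac12\iota_Zdp. \]
Along a fibre of $P$, the vector $z:=d\pi(Z)$ traces the boundary of a convex body in $\xi$, of area $1$, with the origin in its interior. On this fibre $\beta$ equals $\frac12d\alpha(\dot z,z)$. It is thus nowhere zero there, with integral $1$ for the orientation it defines. The vertical field $\partial_\theta$ with $\beta(\partial_\theta)=1$ then generates a principal action. For any connection form $\vartheta$, we have obtained Equation \eqref{eq:normalForm} with $J=1$ and $\gamma_0(\partial_\theta)=0$.

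We now pass from $J$ to $J+1$. Up to an exact form, a term $O(\mu^j)\,d\mu$ equals a term $O(\mu^{j+1})$ without $d\mu$, as one sees by integrating its coefficient from $\mu=0$. Write $\gamma_0(\partial_\theta)=g_0+\partial_\theta g_1$, with $g_0$ a function on $M$. We make four changes of coordinates, skipping the first two if $J=1$. Each of them is computed modulo exact forms and $O(\mu^{J+1})$.
\begin{itemize}
\item We rotate the fibres by the angle $-J\mu^{J-1}g_1$. This adds $\mu\,d(-J\mu^{J-1}g_1)\equiv-\mu^Jdg_1$, so that now $\gamma_0(\partial_\theta)=g_0$.
\item We take $\mu+\mu^Jg_0$ as the new $\mu$. This modifies the family $\alpha_\mu$, but not $\alpha_0$, and achieves $\gamma_0(\partial_\theta)=0$. We can then write $\gamma_0=g_2\alpha-\iota_{Z'}d\alpha$, with $g_2$ a function and $Z'$ a vector field on $P$ satisfying $\alpha(Z')=0$.
\item We apply the time $\mu^{J+1}$ flow of $Z'$. This adds $\mu^J\iota_{Z'}d\alpha$. The coefficient of $d\mu$ it creates is $O(\mu^J)$, because $\alpha_\mu(Z')=O(\mu)$.
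\item We take $\mu^{-1}+\mu^Jg_2$ as the new $\mu^{-1}$. This changes $\mu$ by $O(\mu^{J+2})$ and absorbs the remaining term $\mu^Jg_2\alpha$. \qedhere
\end{itemize}
\end{proof}

\subsection{The characteristic flow}

Let $\lambda_0:=\mu^{-1}\alpha_\mu+\mu\vartheta$. Then
\begin{equation} \label{eq:dlambda}
d\lambda_0=\mu^{-1}\omega_\mu+d\mu\wedge(\vartheta-\mu^{-2}\nu_\mu),
\end{equation}
where $\omega_\mu:=d\alpha_\mu+\mu^2d\vartheta$ and $\nu_\mu:=\alpha_\mu-\mu\partial_\mu\alpha_\mu$ are families of forms on $M$. They reduce to $d\alpha$ and $\alpha$ at $\mu=0$. Let $R_\mu$ be the vector field in $\ker\omega_\mu$ with $\nu_\mu(R_\mu)=1$, so that $R_\mu=R+O(\mu)$. We denote $\vartheta$-horizontal lifts by a tilde.

\begin{corollary} \label{cor:creeping}
For small $\mu$, the characteristics of $S$ are spanned by a vector field
\[ W=W_0+O(\mu^{J-2}),\qquad W_0:=\widetilde R_\mu+\mu^{-2}\partial_\theta . \]
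Over any bounded time interval, the flows of $W$ and $W_0$, together with their first derivatives in time and space, differ by at most a constant times $\mu^{J-C}$. The exponent $C$ is an absolute constant.
\end{corollary}
\begin{proof}
The volume form $\Omega:=2\mu^{-1}\nu_\mu\wedge\omega_\mu\wedge d\mu\wedge\vartheta$ satisfies $\iota_{W_0}\Omega=d\lambda_0\wedge d\lambda_0$. We define $W$ by $\iota_W\Omega=d\lambda\wedge d\lambda$. The two $4$-forms differ by $O(\mu^{J-3})$, which gives the first claim.

The flow $\Phi^t_0$ of $W_0$ is the flow of $\widetilde R_\mu$ followed by the rotation of angle $t/\mu^2$. Its derivatives of order $j$ are bounded by a constant times $\mu^{-3j}$. The flow of $W$ is $\Phi_0^t\circ\Xi_t$, where $\Xi_t$ is generated by $(\Phi_0^t)^*(W-W_0)$. The $C^2$-norm of this vector field is bounded by $\mu^{J}$ times a fixed negative power of $\mu$. Gr\"onwall's inequality for $\Xi_t$ then gives the second claim.
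\end{proof}

That is, a trajectory gyrates with frequency $\mu^{-2}$ while its guiding centre creeps along the Reeb flow.

\section{Reeb orbits that cannot be removed} \label{sec:Reeb}

In this Section only the contact form plays a role. We fix a Riemannian metric on $M$. Projecting along $R$, we identify $\xi$ with $TM/\langle R\rangle$ and with the tangent planes of any surface transverse to $R$. These identifications preserve $d\alpha$.

\subsection{Return maps} \label{ssec:return}

\begin{definition}
A \textbf{family} is a non-empty compact union $K$ of periodic Reeb orbits on which the minimal period $T$ is continuous.
\end{definition}

The \textbf{monodromy} at $q\in K$ is $\Pi:=d\varphi^{T(q)}|_{\xi_q}$. We extend it continuously, as an endomorphism of $\xi$, to a neighbourhood of $K$. An orbit is \textbf{non-degenerate} if $1$ is not an eigenvalue of $\Pi$. Since $\det\Pi=1$, any other orbit is \textbf{unipotent}: the endomorphism $E:=\Pi-\Id$ satisfies $E^2=0$ along it.

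Let $D_q$ be the image under $\exp_q$ of a small disc in $\xi_q$, and fix $m\geq1$. If $q$ is close to some $q_0\in K$, its Reeb trajectory meets $D_q$ at a unique time $T_m(q)$ close to $mT(q_0)$. We write
\[ \varphi^{T_m(q)}(q)=\exp_q(v_m(q)),\qquad v_m(q)\in\xi_q. \]
Both $T_m$ and the \textbf{displacement} $v_m$ are smooth near $K$. Uniformly as $q$ approaches $K$,
\begin{equation} \label{eq:iterates}
v_m=(\Id+\Pi+\dots+\Pi^{m-1})v_1+o(|v_1|).
\end{equation}
Indeed, the return map $\psi$ of a local section satisfies $\psi^{j+1}(x)-\psi^j(x)=(\Pi^j+o(1))(\psi(x)-x)$ in coordinates. This observation is due to Shub and Sullivan \cite{SS}.

\begin{assumption} \label{ass:unipotent}
For the rest of the Section, all periodic orbits are unipotent. We fix a number $\Lambda'>\Lambda$ that is not a period, and we let $K$ be the union of the orbits of minimal period at most $\Lambda'$. \hfill$\triangle$
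\end{assumption}

\begin{lemma} \label{lem:family}
$K$ is a family. Near $K$, the displacement $v_1$ vanishes only on $K$.
\end{lemma}
\begin{proof}
The set $K$ is compact, and it is non-empty by Proposition \ref{prop:Taubes}. Let $q_i\to q$ in $K$. Along a subsequence, $T(q_i)\to mT(q)$ for some $m\geq1$. We apply Equation \eqref{eq:iterates} to the orbit of $q$. We have $v_m(q_i)=0$, and the sum of the powers of a unipotent map is invertible. Hence $v_1(q_i)=0$ for large $i$, and $m=1$. For the second claim, note that $T_1<\Lambda'$ near $K$.
\end{proof}

\subsection{The action function}

We want to describe $K$ as the critical set of a function on a surface, in the spirit of \cite{We,Bo}. Consider first any $1$-form $A\,dt+a_t$ on a product $\Sigma\times\RR/\ZZ$, where $A$ is a function and the $a_t$ are $1$-forms on the surface $\Sigma$. Its differential is
\[ b_t\wedge dt+da_t,\qquad b_t:=dA-\partial_ta_t . \]
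Suppose that $A>0$, the $da_t$ are area forms, and $b_t$ is small. Then the form is contact, and its Reeb field is a positive multiple of
\begin{equation} \label{eq:ReebProduct}
\partial_t+V_t,\qquad\text{where}\quad \iota_{V_t}da_t=b_t .
\end{equation}

\begin{lemma} \label{lem:product}
Suppose $K\neq M$. Then $K$ has a neighbourhood $\Sigma\times\RR/\ZZ$ in which $K=F\times\RR/\ZZ$ and $\alpha=A\,dt+a_t$ is as above. Furthermore, there are $c>0$ and a vector field $Y$ on $\Sigma\setminus F$, with $|Y|\leq1$, such that:
\begin{itemize}
\item[i.] $b_t=0$ at the points of $F$. At any other point, each $b_t$ is either zero or positive on $Y$, and some $b_t$ is non-zero.
\item[ii.] On $(\Sigma\setminus F)\times\{0\}$ we have $d\alpha\big((\Id-\frac12E)v_1,Y\big)\geq c|v_1|$.
\end{itemize}
\end{lemma}
\begin{proof}
We first find a section. The flow, rescaled by $T$, makes $K$ into a principal circle bundle over a compact space $\bar K$ that embeds locally in the plane. The Gysin sequence in \v Cech cohomology and duality in $M$ give
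\[ \check H^2(\bar K;\ZZ)\cong\check H^3(K;\ZZ)\cong H_0(M,M\setminus K;\ZZ)=0. \]
Hence there is a continuous equivariant map $K\to\RR/\ZZ$. We extend it to a neighbourhood, approximate it by a smooth map, and average the result along the flow over a short time interval, fixed beforehand. This produces a smooth map $\sigma$ to $\RR/\ZZ$ with $d\sigma(R)>0$ near $K$ and with degree one on each orbit in $K$.

Set $\Sigma:=\sigma^{-1}(0)$ and $F:=K\cap\Sigma$. We will shrink $\Sigma$ around $F$ several times. Let $\hat\varphi^t$ be the flow of $R/d\sigma(R)$, and let $\psi:=\hat\varphi^1$ be the return map of $\Sigma$. Its fixed points near $F$ are those of $F$, by Lemma \ref{lem:family}. Using the geodesics of $\Sigma$, we set $\psi_s(x):=\exp_x(s\exp_x^{-1}\psi(x))$ for $s\in[0,1]$. Along $F$ we have $d\psi_s=\Id+sE$, so the $\psi_s$ form an isotopy near $F$. Its generator $X_s$ takes at $\psi_s(x)$ the value $v_1(x)+o(|v_1(x)|)$. Since $v_1(\psi_s(x))=(\Id+sE)v_1(x)+o(|v_1(x)|)$, we obtain
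\[ X_s=(\Id-sE)v_1+o(|v_1|). \]

The maps $\Id-sE$ are uniformly invertible near $F$. The segment $\{(\Id-sE)v_1\mid s\in[0,1]\}$ therefore stays at a distance comparable to $|v_1|$ from the origin. Separating the two by a line, and using a partition of unity, we find $Y$ and $c$ such that
\[ d\alpha((\Id-sE)v_1,Y)\geq c|v_1|\qquad\text{for all }s\in[0,1]. \]
This gives (ii). It also gives $d\alpha(X_s,Y)>0$ on $\Sigma\setminus F$, once $\Sigma$ is small.

Choose a smooth non-decreasing $\chi:[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$. The map
\[ (x,t)\quad\mapsto\quad\hat\varphi^t\big(\psi_{\chi(t)}^{-1}(x)\big) \]
is smooth on $\Sigma\times\RR/\ZZ$. It is injective on $F\times\RR/\ZZ$ and a local diffeomorphism at its points, so we may assume it is an embedding. In these coordinates, $R$ is a positive multiple of $\partial_t+\chi'(t)X_{\chi(t)}$. Hence $d\alpha(\,\cdot\,,\partial_t)$, seen as a covector on $\Sigma$, is a positive multiple of $\chi'(t)\,\iota_{X_{\chi(t)}}d\alpha$.

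Lastly, we reparametrise each circle $\{x\}\times\RR/\ZZ$, keeping $t=0$ fixed, so that $\alpha(\partial_t)$ is a constant $A(x)$ along it. This multiplies $d\alpha(\,\cdot\,,\partial_t)$ by a positive function and turns it into $b_t$, proving (i). Over $F$ the contact condition says that $da_t$ is an area form, so the same holds nearby.
\end{proof}

Since $dA=\int_0^1b_t\,dt$, the critical set of $A$ is $F$, and $dA(Y)>0$ elsewhere.

\subsection{Blocks}

We stay in the situation of Lemma \ref{lem:product}. The following is a special case of the isolating blocks of Conley \cite{Co}:

\begin{definition}
A \textbf{block} is a compact surface with corners $B\subset\Sigma$, with $\partial B\cap F=\emptyset$, for which there is an interval $[c_-,c_+]\supset A(B)$ such that $\partial B$ consists of:
\begin{itemize}
\item the curves $B^\pm:=B\cap\{A=c_\pm\}$,
\item finitely many trajectories of $Y$, each running from $B^-$ to $B^+$.
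\end{itemize}
The block is \textbf{essential} if $H_*(B,B^+;\ZZ/2)\neq0$.
\end{definition}

On a surface, homology is the only obstruction to cancelling critical points:

\begin{lemma} \label{lem:cancel}
Let $U$ be an open neighbourhood of $F$ containing no essential block, and let $\eta>0$. Then there is a function $\hat A$ on $\Sigma$, without critical points, such that $\hat A-A$ has compact support in $U$ and
\[ |\hat A-A|\leq\eta,\qquad |d\hat A|\leq|dA|+\eta. \]
\end{lemma}
\begin{proof}
We rescale $Y$ so that $dA(Y)=1$, and write $\Psi^t$ for its flow. Fix $g:\Sigma\to[0,1]$, equal to $1$ near $F$ and with compact support in $U$. Let $\varepsilon>0$ be small. By Sard's theorem, $A(F)$ is contained in the interior of a finite union of disjoint compact intervals $I_j$ of total length less than $\varepsilon$. Choose a smooth $h:\RR\to[0,\varepsilon]$ with $0\leq h'\leq1$ and $h'=1$ on each $I_j$.

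On the compact set $\{0.1\leq g\leq0.9\}$, which avoids $F$, we define
\[ \hat g(x):=g\big(\Psi^{-h(A(x))}(x)\big). \]
With $C$ independent of $\varepsilon$, it satisfies
\[ |\hat g-g|\leq C\varepsilon,\qquad|d\hat g|\leq C,\qquad|d\hat g(Y)|\leq C(1-h'(A)). \]
In particular, $\hat g$ is constant along $Y$ in each $A^{-1}(I_j)$. For a generic $r\in(0.6,0.7)$, the sets
\[ B_j:=A^{-1}(I_j)\cap\big(\{g\geq0.8\}\cup\{\hat g\geq r\}\big) \]
are then disjoint blocks in $U$, whose interiors cover $F$.

None of them is essential. Hence each component of $B_j$ is an orientable surface containing exactly one component of $B_j^+$, and has the same homology as it. If that component is an arc, the surface is a disc with four corners. If it is a circle, the surface is an annulus whose other boundary circle lies in $B_j^-$. Either way it is a product with $I_j$, and the product structure can be chosen so that $A$ is the second coordinate near the boundary. We replace $A$ by this coordinate on every $B_j$. The resulting function $A_1$ has no critical points, but its differential may be large.

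To flatten it, let $\zeta$ be a fixed function of $\hat g$, with values in $[0,1]$, that vanishes where $\hat g\leq0.2$ and is $1$ where $\hat g\geq0.5$. We extend it to $\Sigma$ by these constants. For $0<\kappa<1$, set
\[ \hat A:=A_1-(1-\kappa)\,\zeta\,h(A_1). \]
Then $|\hat A-A|\leq2\varepsilon$. On the blocks $d\hat A=\kappa\,dA_1$, which is non-zero, and is small if $\kappa$ is small. Outside of them $A_1=A$, so $|d\hat A|\leq|dA|+C\varepsilon$ and
\[ d\hat A(Y)\geq\kappa h'(A)+(1-h'(A))(1-C\varepsilon)>0. \]
We conclude by choosing first $\varepsilon$ and then $\kappa$.
\end{proof}

\subsection{Existence of essential blocks}

For isolated orbits, the property in the next statement is analogous to the non-vanishing of local contact homology \cite{HM}. Here $F$ may be any compact set, and Floer theory enters only through Proposition \ref{prop:Taubes}.

\begin{proposition} \label{prop:essential}
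Suppose that Assumption \ref{ass:unipotent} holds and $K\neq M$. Then every neighbourhood of $F$ contains an essential block.
\end{proposition}
\begin{proof}
Otherwise, all small neighbourhoods $U$ of $F$ satisfy the hypothesis of Lemma \ref{lem:cancel}. We modify $\alpha$ over $U$ in two steps. All limits below are taken as $U$ shrinks to $F$ and $\eta\to0$.

\emph{Step 1: making the form invariant near $K$.} Let $\bar a:=\int_0^1a_t\,dt$ and $e_t:=a_t-\bar a$. At the points of $F$ we have $\partial_ta_t=dA-b_t=0$, so $|e_t|\leq C\dist(\cdot,F)$. Take a cutoff $\rho:\Sigma\to[0,1]$, supported in $U$ and equal to $1$ near $F$, with $|d\rho|\dist(\cdot,F)\leq\eta$. One is obtained by smoothing a slowly varying function of $\log\dist(\cdot,F)$. For $s\in[0,1]$, set
\[ \alpha^s:=\alpha-s\rho\,e_t . \]
For this form the function $A$ is unchanged, while $b_t$ and $da_t$ are replaced by
\[ (1-s\rho)\,b_t+s\rho\,dA\qquad\text{and}\qquad(1-s\rho)\,da_t+s\rho\,d\bar a-s\,d\rho\wedge e_t . \]
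The first expression tends to zero on $U$ and still satisfies property (i) of Lemma \ref{lem:product}. The second is an area form bounded away from zero. So the $\alpha^s$ are contact forms and, by Equation \eqref{eq:ReebProduct}, their Reeb fields converge uniformly to $R$.

\emph{Step 2: removing the critical points.} Let $U'$ be the interior of $\{\rho=1\}$. We apply Lemma \ref{lem:cancel} to $U'$ and set
\[ \hat\alpha:=(\hat A/A)\,\alpha^1 . \]
Over $U'$ this form is independent of $t$, and its $b_t$ is $d\hat A$. Since $dA$ vanishes on $F$, the factor $\hat A/A$ tends to $1$ in $C^1$. Hence the Reeb field $\hat R$ of $\hat\alpha$ also converges uniformly to $R$.

We glue $Y$ to the gradient of $\hat A$, making the transition in the part of $U'$ where $\hat A=A$. The result is a nowhere vanishing field $\hat Y$ on all of $\Sigma$. At every point, each $b_t$ of $\hat\alpha$ is either zero or positive on $\hat Y$, and some $b_t$ is non-zero.

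\emph{Conclusion.} Since $\rho e_t\to0$ uniformly, Gray stability shows that $\hat\alpha$ is eventually diffeomorphic to $g\alpha$, with $1/2\leq g\leq2$. By Proposition \ref{prop:Taubes}, $\hat R$ has an orbit of period at most $\Lambda$. The periods are bounded below because $\hat R\to R\neq0$. Along a subsequence, these orbits thus converge to a periodic orbit of $R$, which lies in $K$. So eventually they project to closed curves in a small disc of $\Sigma$.

On that disc, Kamke's theorem provides a first integral of $\hat Y$ without critical points. By Equation \eqref{eq:ReebProduct}, the velocity of the projected curve is at each time either zero or transverse to $\hat Y$, always with the same sign. It is not identically zero, because $b_t$ does not vanish for all $t$ at any point. The first integral is then monotone and non-constant along a closed curve, which is absurd.
\end{proof}

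\section{Closing up creeping trajectories} \label{sec:closing}

\subsection{The three cases}

By Section \ref{sec:Reeb}, at least one of the following holds:
\begin{itemize}
\item[(A)] There is a non-degenerate orbit. We let $K$ be this orbit.
\item[(B)] Assumption \ref{ass:unipotent} holds and $K=M$.
\item[(C)] Assumption \ref{ass:unipotent} holds and $K\neq M$.
\end{itemize}

In each case, $P$ has a trivialisation over every orbit of $K$, whose homotopy class depends continuously on the orbit. In (A) we pick any. In (B) and (C) we use the closed path of maps $d\varphi^t\circ(\Id-\frac tTE)$, $t\in[0,T]$, which frames $\xi$ along the orbit.

Fix a radius so small that the tubular neighbourhoods of this radius of the orbits of $K$ are solid tori. A loop in $(0,\mu_0)\times P$ lying over one of these tubes has \textbf{type} $(m,k)$ if it winds $m$ times around the tube and $k$ times around the fibre of $P$. If the radius is small enough, the type does not depend on the tube, since the period and the trivialisation are continuous on $K$. Write $T_K:=\max_KT$. Our goal is:

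\begin{proposition} \label{prop:existence}
Let $m\geq1$. In case (A), assume that $1$ is not an eigenvalue of $\Pi^m$. Then, for all sufficiently large $k$, there is a closed geodesic of length at most $3\sqrt{mkT_K}$ whose lift has type $(m,k)$.
\end{proposition}

Case (A) is the sub-Finsler version of the result of \cite{CdV}. The scheme of the proof, in which one solves for the twisting variable and then takes a critical point, is that of the Birkhoff--Lewis theorem \cite{Mo}. It is related as well to the construction of closed orbits in strong magnetic fields on surfaces \cite{Gi}.

We fix $m$, and constants may depend on it. From now on $O(\cdot)$ denotes a uniform bound. We write $o(1)$ for a quantity that is uniformly small when $k$ is large and the base point is close to $K$.

\subsection{Tuning the magnetic momentum}

Let $y\in P$ lie over a point $q$ close to $K$. We follow the $W$-trajectory of $(\mu,y)$ until its projection meets $D_q$, at a time close to $T_m(q)$. We write its endpoint as
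\[ (\mu+\Delta,\,y'),\qquad\pi(y')=\exp_q(v),\qquad v\in\xi_q . \]
We then transport $y'$ horizontally along the ray from $\exp_q(v)$ to $q$. The whole path starts and ends in the same fibre of $P$. Its total angle of rotation, measured in the trivialisation, is a real number $G$.

For the model field $W_0$ these quantities are
\[ \Delta=0,\qquad v=v_m(q,\mu),\qquad G=\mu^{-2}T_m(q,\mu)+h(q,\mu). \]
Here $v_m(q,\mu)$ and $T_m(q,\mu)$ are the displacement and return time of $R_\mu$, and $h$ is a holonomy. All three are smooth up to $\mu=0$. By Corollary \ref{cor:creeping} we can fix $J>11$, independent of $m$, such that the values for $W$ differ from these by $O(\mu^{10})$ in the $C^1$-norm in $(\mu,y)$.

\begin{lemma} \label{lem:tuning}
For large $k$, the equation $G=k$ has a smooth solution $\mu=\mu(y)$. Along it, as functions of $y$:
\begin{itemize}
\item $\sqrt k\,\mu=\sqrt{T_m(q)}+O(\mu)$, $v=v_m(q)+O(\mu)$ and $\Delta=O(\mu^{10})$, all in $C^1$.
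\item $\partial_\theta\mu$ and $\partial_\theta v$ are $O(\mu^{10})$.
\end{itemize}
\end{lemma}
\begin{proof}
In terms of $u=\sqrt k\,\mu$, the equation reads $u^{-2}T_m(q)+O(k^{-1/2})=1$, with an error that is bounded in $C^1$. The implicit function theorem gives the first item. The second holds because the model values do not depend on $\theta$.
\end{proof}

\subsection{Broken characteristics}

Since $G$ is now an integer, the horizontal path $y_s$ over $\exp_q((1-s)v)$ joins $y_0=y'$ to $y_1=y$. We close the trajectory with the \textbf{jump}
\[ \jmath(s):=(\mu+(1-s)\Delta,\;y_s),\qquad s\in[0,1]. \]
The resulting loop has type $(m,k)$. We write $\Acal(y)$ for the integral of $\lambda$ over it. The loop is a closed characteristic when $v$ and $\Delta$ vanish. In that case, since $\lambda(W)=2\mu^{-1}+O(1)$ in the normal form,
\begin{equation} \label{eq:length}
\Acal(y)=(2+o(1))\sqrt{kT_m(q)}\leq3\sqrt{mkT_K},
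\end{equation}
and this is the length of the corresponding geodesic.

The jump can be read from the differential of the action:

\begin{lemma} \label{lem:variation}
For $X\in T_qM$ with $|X|\leq1$,
\begin{align}
d\Acal(\partial_\theta)&=\Delta+O(\mu^8)(|\Delta|+|v|), \label{eq:verticalVariation}\\
\mu\,d\Acal(\widetilde X)&=d\alpha\big(v,\tfrac12(\Id+\Pi^m)X\big)+o(1)|v|+O(|\Delta|/\mu). \label{eq:horizontalVariation}
\end{align}
\end{lemma}
\begin{proof}
The characteristic part of the loop does not contribute to the first variation. For $\zeta\in T_yP$ we thus have
\[ d\Acal(\zeta)=\int_0^1d\lambda(\partial_\zeta\jmath,\partial_s\jmath)\,ds,\qquad\partial_s\jmath=-\Delta\,\partial_\mu+\widetilde w_s, \]
where $w_s=-v+O(|v|^2)$ in any chart. Recall that $d\lambda$ differs by $O(\mu^{J-1})$ from the form in Equation \eqref{eq:dlambda}, which is $O(\mu^{-2})$.

If $\zeta=\partial_\theta$, Lemma \ref{lem:tuning} gives $\partial_\zeta\jmath=\partial_\theta+O(\mu^{10})$. Since $\iota_{\partial_\theta}d\lambda_0=-d\mu$, Equation \eqref{eq:verticalVariation} follows.

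If $\zeta=\widetilde X$, then $\partial_\zeta\jmath$ is bounded and its $\mu$-component is $O(\mu)$. Its projection to $M$ is
\[ X_s=sX+(1-s)\Pi^mX+o(1)\mod R. \]
Because $v\in\xi_q$, we have $\nu_\mu(w_s)=O(|v|^2+\mu|v|)=o(1)|v|$. The summand $d\mu\wedge(\vartheta-\mu^{-2}\nu_\mu)$ therefore contributes $o(1)|v|+O(|\Delta|/\mu)$ to $\mu\,d\Acal(\widetilde X)$. The summand $\mu^{-1}\omega_\mu$ contributes $\int_0^1d\alpha(v,X_s)\,ds+o(1)|v|$. This proves Equation \eqref{eq:horizontalVariation}.
\end{proof}

\begin{corollary} \label{cor:critical}
In cases (B) and (C), let $k$ be large and $q$ close to $K$. If $y$ is a critical point of $\Acal$, or in case (C) of its restriction to $P|_{\Sigma\times\{0\}}$, then $v=0$ and $\Delta=0$.
\end{corollary}
\begin{proof}
Equation \eqref{eq:verticalVariation} gives $\Delta=O(\mu^8)|v|$. The map $\frac12(\Id+\Pi^m)$ is uniformly invertible near $K$, and the available vectors $X$ span $TM/\langle R\rangle$. Equation \eqref{eq:horizontalVariation} then gives $|v|\leq o(1)|v|$.
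\end{proof}

\subsection{Removing the jump}

\begin{proof}[Proof of Proposition \ref{prop:existence}]
By Equation \eqref{eq:length}, it suffices to find $y$ with $v=0$ and $\Delta=0$.

\emph{Case (A).} Fix $q_0\in K$. The restriction of $v_m$ to $D_{q_0}$ has a zero at $q_0$, with invertible differential $\Pi^m-\Id$. By Lemma \ref{lem:tuning} and the implicit function theorem, the zeroes of $v$ in $P|_{D_{q_0}}$ near the fibre over $q_0$ form a circle, with tangent vector $\zeta=\partial_\theta+O(\mu^{10})$. On this circle, Lemma \ref{lem:variation} gives $d\Acal(\zeta)=(1+o(1))\Delta$. So $\Delta$ vanishes where $\Acal$ attains its maximum on the circle.

\emph{Case (B).} The function $\Acal$ is defined on the closed manifold $P$. It has a critical point, and Corollary \ref{cor:critical} applies.

\emph{Case (C).} We identify $\Sigma$ with $\Sigma\times\{0\}$. On $F$ we have $E^2=0$, so $\frac12(\Id+\Pi^m)=\Id+\frac m2E$ preserves $d\alpha$ and has inverse $\Id-\frac m2E$. Equation \eqref{eq:iterates} reads $v_m=m(\Id+\frac{m-1}2E)v_1+o(|v_1|)$. With property (ii) of Lemma \ref{lem:product}, we deduce
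\[ d\alpha\big(v_m,\tfrac12(\Id+\Pi^m)Y\big)=m\,d\alpha\big((\Id-\tfrac12E)v_1,Y\big)+o(|v_1|)\geq(mc-o(1))|v_1|. \]
We substitute this in Equation \eqref{eq:horizontalVariation} and use Lemma \ref{lem:tuning}. We obtain a neighbourhood $U$ of $F$ over which, for all large $k$, Corollary \ref{cor:critical} applies and
\[ \mu\,d\Acal(\widetilde Y)\geq\tfrac c2|v_1|-O(\mu). \]

Proposition \ref{prop:essential} provides an essential block $B\subset U$, which does not depend on $k$. Near $\partial B$ the function $|v_1|$ is bounded away from zero. Hence, for large $k$, we have $d\Acal(\widetilde Y)>0$ near the boundary of $P|_B$.

Suppose that $\Acal|_{P|_B}$ has no critical points. Gluing $\widetilde Y$ to its gradient, we obtain a vector field on $P|_B$ along which $\Acal$ increases strictly and that agrees with $\widetilde Y$ near the boundary. By compactness every trajectory exits, and it can only do so through $P|_{B^+}$, transversely. The flow is then a deformation retraction of $P|_B$ onto $P|_{B^+}$.

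No component of $B$ is closed, because $d\alpha$ is an exact area form on it. So $P|_B\cong B\times\SS^1$, and the K\"unneth formula gives $H_*(B,B^+;\ZZ/2)=0$. This contradicts the choice of $B$. Therefore there is a critical point, and Corollary \ref{cor:critical} concludes the proof.
\end{proof}

\subsection{Counting}

\begin{proof}[Proof of the Theorem]
Proposition \ref{prop:existence} applies to all primes $m$, with at most one exception in case (A). A closed characteristic of type $(m,k)$ with $m\nmid k$ is simple, because the type is multiplied by $d$ when a loop is traversed $d$ times. Different types give different characteristics and so, by Lemma \ref{lem:lifts}, different prime closed geodesics.

For each such $m$ we count the large integers $k\leq L^2/(9mT_K)$ not divisible by $m$. For any finite set $\mathcal P$ of these primes, we obtain
\[ \liminf_{L\to\infty}\frac{\Ncal(L)}{L^2}\geq\frac1{9T_K}\sum_{m\in\mathcal P}\frac1m\Big(1-\frac1m\Big). \]
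The sum over all primes diverges. The claim about images follows from Lemma \ref{lem:lifts}.
\end{proof}

\begin{remark}
Convexity was used only to interpret characteristics as geodesics. In Proposition \ref{prop:normalForm} it is enough that the fibres of $P$ be transverse to the radial direction. Hence every smooth fibrewise star-shaped cylinder in $T^*M$, invariant under translations along $\Ann(\xi)$ and with compact quotient, has infinitely many closed characteristics. \hfill$\triangle$
\end{remark}

Dimension $3$ entered in three places: the single frequency of gyration, Proposition \ref{prop:Taubes}, and the cancellation of critical points on a surface. We do not treat higher dimensions.

\begin{question}
Does every closed contact sub-Finsler manifold of dimension at least $5$ have infinitely many closed geodesics? \hfill$\triangle$
\end{question}

\begin{question}
There are about $L^2\log L$ coprime pairs $(m,k)$ with $mk\leq L^2$, but our estimates are not uniform in $m$. Is $\Ncal(L)$ always bounded below by a positive multiple of $L^2\log L$, for large $L$? \hfill$\triangle$
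\end{question}

\end{document}
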